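\documentclass[10pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=2.8cm,right=2.8cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
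\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\flb}{\bar{\mathfrak{l}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dBr}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title{Euler systems for self-dual Hecke characters over arbitrary CM fields}
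\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field, $p$ an odd prime, $\Sigma$ a $p$-adic CM type of $K$, and $\chi$ a conjugate self-dual character of $K$. We prove that $\chi$ has a non-zero anticyclotomic Euler system with local conditions $\Sigma$ if and only if a certain root number is $-1$. The norm relations hold at every split prime away from $p$ and the conductor. The base class comes from Heegner points, and it vanishes at a weight two specialization exactly when the central derivative of the Hecke $L$-function does. This extends a theorem of Do for factorizable characters of biquadratic fields. We also deduce a divisibility in the Heegner point main conjecture for $\chi$, with no hypothesis on the class number, the conductor or the residual character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a CM field with maximal totally real subfield $F$, let $d=[F:\Q]$, and let $\cc\in G_F$ be a complex conjugation. Let $\cO$ be the ring of integers of a finite extension $E/\Q_p$, and let $\varepsilon$ be the $p$-adic cyclotomic character. We consider a continuous character $\chi:G_K\to\cO^\times$ which is \emph{self-dual}, meaning that $\chi\chi^\cc=\varepsilon$. For example, $\chi$ may be the $p$-adic avatar of a conjugate self-dual Hecke character of any infinity type and any conductor. Our only hypothesis is the following:
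\begin{itemize}
\item $p$ is odd, and every prime of $F$ above $p$ splits in $K$.
\end{itemize}
Fix an isomorphism $\Qpb\simeq\C$ and a $p$-adic CM type $\Sigma$, that is, a choice of one prime of $K$ above each prime $\fp\mid p$ of $F$.

Let $S$ be the set of primes of $F$ which divide $p$, ramify in $K$, or lie below a prime where $\chi$ ramifies. Let $\cL$ be the set of \emph{all} primes $\ell\notin S$ of $F$ that split in $K$, and write $\ell=\fl\flb$. Let $\cN$ be the set of squarefree products of primes in $\cL$. For an ideal $\fm$ of $\cO_F$, let $K[\fm]$ be the largest $p$-extension of $K$ in the ring class field of conductor $\fm$. For $n\in\cN$ put
\[
G_n=\Gal(K[np^\infty]/K),\qquad R_n=\cO\dBr{G_n}.
\]
We write $\Sel_\Sigma$ for the group of cohomology classes which are locally trivial at the primes in $\Sigma^\cc$. Thus $\Sel_\Sigma(K[np^\infty],\cO_\chi)\subset H^1_{\rm Iw}(K[np^\infty],\cO_\chi)$.

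A \emph{point of level $n$} is a character $\chi'=\chi\nu^{-1}$, where $\nu:G_n\to\Qpb^\times$ is continuous. An Iwasawa cohomology class $x$ has a specialization $x(\chi')\in H^1(K,V_{\chi'})$, where $V_{\chi'}=\Qpb(\chi')$. We call $\chi'$ \emph{algebraic} if it is the avatar of an algebraic Hecke character. A self-dual character $\lambda$ has \emph{type $\Sigma$} if it has finite order on the inertia groups at the primes in $\Sigma^\cc$. Such a character is algebraic, and its theta series has parallel weight two. We place the center of $L(\lambda,s)$ at $s=1$ and write $W(\lambda)$ for the root number. The points of type $\Sigma$ are Zariski dense at each level, and they all have the same root number (Lemma \ref{lem:sign}). We denote it by $W(\chi,\Sigma)$.

Our main theorem says that this sign decides whether $\chi$ has an Euler system.

\begin{thmx}[Theorem \ref{thm:main}]\label{thmA}
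If $W(\chi,\Sigma)=-1$, there are classes
\[
\bz_n\in\Sel_\Sigma(K[np^\infty],\cO_\chi),\qquad n\in\cN,
\]
with the following properties.
\begin{enumerate}
\item[(a)] Whenever $n\ell\in\cN$,
\[
\Norm^{K[n\ell p^\infty]}_{K[np^\infty]}(\bz_{n\ell})=P_\fl(\Frob_\fl)\,\bz_n,
\]
where $P_\fl(X)=\det(1-X\Frob_\fl\mid\cO_{\chi^{-1}}(1))$ and $\Frob_\fl$ is the geometric Frobenius.
\item[(b)] No non-zero element of $R_n$ annihilates $\bz_n$.
\item[(c)] For every point $\lambda$ of level $1$ and type $\Sigma$,
\[
\bz_1(\lambda)\neq0\quad\Longleftrightarrow\quad L'(\lambda,1)\neq0.
\]
\end{enumerate}
If $W(\chi,\Sigma)=+1$, then $\Sel_\Sigma(K[np^\infty],\cO_\chi)=0$ for every $n\in\cN$.
\end{thmx}

\begin{rmk*}
Do \cite[Thm.~A]{Do} constructs classes satisfying (a) in the following setting. The field $K$ is biquadratic, and $\chi$ is a product of characters coming from its two imaginary quadratic subfields. The prime $p$ splits completely in $K$, is prime to $6h_K$ and to the conductors, and exceeds one of the weights. Moreover the primes $\ell$ are restricted by a Frobenius condition. Theorem \ref{thmA} needs none of these conditions.
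\end{rmk*}

\begin{rmk*}
Changing $\Sigma$ at one prime $\fp$ multiplies $W(\chi,\Sigma)$ by $(-1)^{[F_\fp:\Q_p]}$. So if $p$ splits completely, every self-dual $\chi$ has a non-zero Euler system for exactly half of the types $\Sigma$.
\end{rmk*}

The system of Theorem \ref{thmA} is a multiple of a system for which the usual Euler system bound is an equality. Let $\cS_n$ and $\cX_n$ be the cohomology groups in degrees $1$ and $2$ of the Selmer complex defined in \S\ref{subsec:complex}. They play the roles of the compact Selmer group and of the dual of the discrete one. The module $\cS_n$ is realized inside a free $R_n$-module, and $I(x)$ denotes the ideal generated by the coordinates of $x\in\cS_n$.

\begin{thmx}[Theorem \ref{thm:optimal}]\label{thmB}
If $W(\chi,\Sigma)=-1$, there are classes $\bz_n^0\in\cS_n$ satisfying {\rm(a)} and {\rm(b)} such that
\[
\Fitt^1_{R_n}(\cX_n)=I(\bz^0_n)^2
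\]
for every $n\in\cN$. For every algebraic point $\chi'$ of level $n$, of any infinity type,
\[
\bz_n^0(\chi')\neq0\quad\Longleftrightarrow\quad\dim\Sel_\Sigma(K,V_{\chi'})=1.
\]
\end{thmx}

Let $\cH\subset\cS_1$ be the submodule generated by the Heegner classes (see \S\ref{subsec:IMC}). It contains $\bz_1$.

\begin{thmx}[Theorem \ref{thm:IMC}]\label{thmC}
Suppose that $W(\chi,\Sigma)=-1$ and $d\geq2$. After multiplication by a power of $p$, every $y\in\cH$ is the base class of a system satisfying {\rm(a)}. The modules $\cS_1$ and $\cX_1$ have rank one, and if $y$ has trivial annihilator then
\[
\chr(\cX_{1,\rm tors})\supset\chr(\cS_1/R_1y)^2\qquad\text{in }R_1[1/p].
\]
\end{thmx}

We do not treat $p=2$, or primes $p$ for which $K$ has no $p$-adic CM type. The classes $\bz_n$ with $n\neq1$ are produced algebraically, and we do not show that they come from cycles. Their link with $L$-values is through the Gross--Zagier formula. We prove neither a reciprocity law with the Katz $p$-adic $L$-function nor the equality $\cH[1/p]=R_1[1/p]\bz_1^0$.

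\subsection{Relation to previous works}

The closest result is that of Do \cite{Do}, who uses diagonal cycles on three modular curves. Theorems \ref{thmB} and \ref{thmC} should be compared with \cite[\S6.4]{Do}, which relies on the forthcoming theory of split anticyclotomic Euler systems of Jetchev--Nekov\'a\v{r}--Skinner. We use their notion of Euler system but none of their results. When $d=1$ one has elliptic units, see Agboola--Howard \cite{AH}. Over general CM fields, Lee \cite{Lee} treats anticyclotomic characters, which are not self-dual, and Disegni \cite{Di2} treats representations of even dimension under a modularity hypothesis. The vanishing in sign $+1$ is the analogue of an expectation stated in \cite{Di2}.

Our proof has three steps. First we take Heegner points over ring class fields of $K$ on an abelian variety with complex multiplication by the same field. This idea is due to Bertolini--Darmon--Prasanna \cite{BDP} and, over CM fields, to Burungale--Disegni \cite{BD}. The vectors at $p$ are those of \cite{Di1}. The non-vanishing of these points is a case of Mazur's conjecture, for which see Cornut--Vatsal \cite{CV} and Aflalo--Nekov\'a\v{r} \cite{AN}. We prove the form that we need by Cornut's method \cite{Co}.

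The norm relations of Heegner points contain an unwanted Euler factor. As in Loeffler--Zerbes \cite{LZ} and \cite{Do}, it is a unit on a suitable set of primes. In the second step we run Kolyvagin's argument on that set. The induction follows McCallum's account \cite{Mc}, and the $\Z_p^d$-extension is used as in Rubin \cite[Ch.~4]{Ru}.

The third step reaches all split primes. We represent the Selmer complex by an alternating matrix, in the spirit of Mazur--Rubin \cite{MR}, and show that its Pfaffians satisfy (a). This is a self-dual analogue of the determinantal Euler systems of Burns--Sano \cite{BS}. The second step then shows that the Heegner classes are multiples of the base class of this system.

\section{Preliminaries}

\subsection{Ring class towers}\label{subsec:towers}

We normalize the reciprocity map $\rec$ so that uniformizers map to the arithmetic Frobenius $\sigma_w=\Frob_w^{-1}$. Hats denote finite ad\`eles. Put $\cO_\fm=\cO_F+\fm\cO_K$. The ring class field $H[\fm]$ has Galois group $\widehat K^\times/K^\times\widehat F^\times\widehat\cO_\fm^\times$ over $K$. We have $G_n\simeq\Delta_n\times\Gamma$, where $\Delta_n$ is a finite $p$-group and $\Gamma\simeq\Z_p^d$ does not depend on $n$. The following facts follow from class field theory, since a unit of the form $a/\bar a$ with $a\in K^\times$ is a root of unity.
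\begin{enumerate}
\item[(R1)] The group $K^\times/F^\times$ is discrete in $\widehat K^\times/\widehat F^\times$. If $\fm\mid\fm'$ and $\fm$ is divisible by a large power of $p$, then $\Gal(H[\fm']/H[\fm])=\widehat\cO_\fm^\times/\widehat\cO_{\fm'}^\times$. In particular the kernel of $G_{n\ell}\to G_n$ is the $p$-part of $(\cO_F/\ell)^\times$, and it is the inertia group at $\fl$ and at $\flb$.
\item[(R2)] A prime of $K$ which is split over $F$ has infinite decomposition group in $\Gamma$. Every other prime splits completely in $K[np^\infty]$. An inert prime not dividing $\fm$ splits completely in $H[\fm]/K$.
\end{enumerate}

Let $\Psi_n:G_K\to R_n^\times$ be the tautological character. Let $T_n$ be $R_n$ with $G_K$ acting by the self-dual character $\theta=\theta_n=\chi\Psi_n^{-1}$. Shapiro's lemma identifies $H^1_{\rm Iw}(K[np^\infty],\cO_\chi)$ with $H^1(K,T_n)$, and the norm map with the map induced by $R_{n\ell}\to R_n$. For $\ell\nmid n$ the Euler factor in Theorem \ref{thmA} is
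\begin{equation}\label{eq:P}
P_\ell:=P_\fl(\Frob_\fl)=1-\theta(\sigma_\fl)/N\ell=1-\theta(\sigma_{\flb})^{-1}\in R_n.
\end{equation}

Let $\FF$ be the residue field of $\cO$, and let $\fn$ be the kernel of $R_n\to\FF\dBr{\Gamma}$. The ring $R_n$ is reduced, complete and local, and the prime $\fn$ contains all its minimal primes. If $g\in G_K$ has non-trivial image in $\Gamma$, then $\theta(g)-1\notin\fn$, so $\theta(g)-1$ is not a zero divisor. By (R2), $P_\ell\notin\fn$.

A \emph{branch} of level $n$ is the set of points $\chi\nu^{-1}$ with $\nu|_{\Delta_n}$ fixed. The branches are the geometric components of $\operatorname{Spec}R_n[1/p]$.

It will be convenient to have canonical cocycles. Fix $g\in G_K$ with $e:=\varepsilon(g)-1\neq0$, and put $g_0=g\cc g\cc^{-1}$. Every self-dual character $\vartheta$, with values in any ring, satisfies $\vartheta(g_0)-1=e$. If a class $x$ with coefficients in $\vartheta$ is represented by a cocycle $\gamma$, then
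\begin{equation}\label{eq:canonical}
x^\natural(\sigma)=e\gamma(\sigma)-(\vartheta(\sigma)-1)\gamma(g_0)
\end{equation}
is a cocycle representing $ex$. It depends only on $x$, is linear in $x$, and commutes with change of coefficients.

\subsection{Self-dual characters and root numbers}\label{subsec:signs}

An algebraic self-dual character $\chi'$ is pure of weight $-1$. Hence it has infinite order on every decomposition group, and $H^i(K_w,V_{\chi'})=0$ for all $i$ when $w\nmid p$. If $\lambda$ has type $\Sigma$, then $H^1_f$ is all of $H^1$ at the primes above $\Sigma$ and is zero at the primes above $\Sigma^\cc$, over any finite extension of $K$. Thus $\Sel_\Sigma(K,V_\lambda)$ is the Bloch--Kato Selmer group $H^1_f(K,V_\lambda)$.

\begin{lem}\label{lem:sign}
\begin{enumerate}
\item Each branch contains points of type $\Sigma$. They form one orbit under the finite order characters of $\Gamma$, so they are countable and Zariski dense.
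\item All points of type $\Sigma$, of all levels, have the same root number $W(\chi,\Sigma)$. Changing $\Sigma$ at $\fp$ multiplies it by $(-1)^{[F_\fp:\Q_p]}$.
\item There are infinitely many primes $\fq\nmid p$ of $F$, inert in $K$, which are the conductor of a ring class character $\xi_0$ of order prime to $2p$. For any such $\xi_0$ and any $\lambda$ of type $\Sigma$ unramified at $\fq$, we have $W(\lambda\xi_0^{\pm2})=-W(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\eta$ be the quadratic character of $K/F$. On $F_\infty^\times$ it agrees with the character $\prod z/|z|$ of $K_\infty^\times$, where the product is over the complex CM type given by $\Sigma$. Hence the two extend to a Hecke character of $K$. After a twist by a half power of the norm, this character or its conjugate gives a self-dual character $\lambda_0$ of type $\Sigma$.

The composite of any self-dual character $\chi'$ with the transfer equals $\varepsilon$ on $G_K$ and $1$ on $\cc$, so it is $\eta\varepsilon$. Therefore $\chi'/\lambda_0$ is a character of some group $\Gal(H[\fm p^\infty]/K)$, which is the product of $\Gamma$ and a finite group. So a twist of $\chi'$ by a character of $\Gamma$ has type $\Sigma$. Finally, a character of $\Gamma$ which has finite order on the inertia groups at $\Sigma^\cc$ has finite order.

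(2) Write the root number as a product over the places of $F$, using an additive character of $\mathbb A_K/K$ trivial on $\mathbb A_F$. The factors at split places are $1$. By (R2), the factors at the other finite places are the same for all points. The factor at a real place depends only on the complex CM type, and changes sign when that type is changed at the place \cite[\S2]{GGP}.

(3) Let $r$ be a prime not dividing $p$ or the number of roots of unity in $K$. Choose $\fq$ whose Frobenius in $K(\mu_r)/F$ is complex conjugation. Then $r\mid N\fq+1$, so $r$ divides $[H[\fq]:H[1]]$, and there is a $\xi_0$ of $r$-power order. Any $\xi_0$ as in the statement is trivial at the non-split places other than $\fq$. At $\fq$, twisting by $\xi_0^{\pm2}$ raises the conductor exponent from $0$ to $1$. This changes the local sign \cite[Prop.~3.1]{GGP}.
\end{proof}

\begin{prop}\label{prop:rank0}
If $\mu$ is self-dual of type $\Sigma$ and $L(\mu,1)\neq0$, then $H^1_f(K,V_\mu)=H^1_f(K,V_{\mu^\cc})=0$.
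\end{prop}

\begin{proof}
We use the following case of Nekov\'a\v{r} \cite[Thm.~A]{N2}, in which complex multiplication is allowed. Let $\pi$ be a Hilbert newform of parallel weight two and trivial central character, with self-dual $p$-adic representation $V$. Let $K'/F$ be a CM extension over which the central $L$-value of $\pi$ is non-zero. If some $g\in G_F\smallsetminus G_{K'}$ acts on $V$ with one eigenvalue equal to $1$ and the other of infinite order, then $H^1_f(K',V)=0$.

Take for $\pi$ the theta series of $\mu$, so that $V=\Ind_K^F\mu=\Ind_K^F\mu^\cc$. The twist $\pi\otimes\eta\simeq\pi$ has root number $+1$. By Friedberg--Hoffstein \cite[Thm.~B]{FH}, infinitely many quadratic characters with the same archimedean components as $\eta$ give twists of $\pi$ with non-zero central value. So we may choose $K'$ as above, ramified at a prime where $V$ is unramified. An inertia group at a prime of $\Sigma$ contains an element with the required eigenvalues. If it lies in $G_{K'}$, multiply it by an inertia element at the new prime. Thus $H^1_f(K',V)=0$, hence $H^1_f(F,V)=0$, and we conclude by Shapiro's lemma.
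\end{proof}

\section{The construction of Heegner classes}

\subsection{The Gross--Zagier formula}

By a \emph{pair} $(\lambda,\xi)$ we mean a self-dual character $\lambda$ of type $\Sigma$ and a ring class character $\xi$ of finite order, such that $W(\lambda)=-1$ and $W(\lambda\xi^{-2})=+1$. We put
\[
\varphi=\lambda\xi^{-1},\qquad\mu=\lambda\xi^{-2}.
\]
In this section $\nu$ denotes a finite order character of $G_1$. The theta series $\pi$ of $\varphi$ has parallel weight two and trivial central character, and
\begin{equation}\label{eq:split}
(\Ind_K^F\varphi)|_{G_K}\otimes\xi\nu=\lambda\nu\oplus(\mu\nu^{-1})^\cc.
\end{equation}
So the Rankin--Selberg $L$-function of $\pi$ and $\xi\nu$ has sign $-1$ and central derivative $L'(\lambda\nu,1)L(\mu\nu^{-1},1)$.

We recall the setting of Yuan--Zhang--Zhang \cite[Ch.~1 and 3]{YZZ}. The local signs determine a quaternion algebra $B\supset K$ over $F$, split at exactly one real place. By (R2) it does not depend on $\nu$. The associated Shimura curves $X_U$ are connected over $F$, and
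\[
X_U(\C)=B^\times\backslash(\C\smallsetminus\mathbf R)\times\widehat B^\times/U,
\]
with cusps added if necessary. There is an abelian variety $A/F$ whose endomorphism ring $\cO_A$ is the ring of integers of a totally real field, and an embedding $\cO_A\to\Qpb$ which cuts out $\Ind_K^F\varphi$ from $V_pA$. All extensions of scalars below are along this embedding.

Let $\pi_A$ be the subspace of $\varinjlim_U\Mor_F(X_U,A)\otimes\Q$ formed by the maps that kill the Hodge class on each geometric component. Then $\pi_A\otimes\Qpb=\otimes_v\pi_v$ is the finite part of the Jacquet--Langlands transfer of $\pi$. For one of the two fixed points $z_0$ of $K^\times$, the map $x(f)=f([z_0,1])$ satisfies
\begin{equation}\label{eq:shimura}
x(f)^{\rec(t)}=x(tf)\qquad(t\in\widehat K^\times).
\end{equation}
Put $x_{\xi\nu}(f)=\int\xi\nu(\sigma)\,x(f)^\sigma\,d\sigma\in A(K^{\rm ab})\otimes\Qpb$, the integral being over $\Gal(K^{\rm ab}/K)$.

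\begin{thm}[Tunnell, Saito, Yuan--Zhang--Zhang {\cite[Thms.~1.2 and 1.3]{YZZ}}]\label{thm:YZZ}
For each finite place $v$ there is a non-zero linear form $l_v$ on $\pi_v$, unique up to a scalar, with $l_v(tf)=\xi\nu(t)^{-1}l_v(f)$ for $t\in K_v^\times$. We have $x_{\xi\nu}(f)\neq0$ if and only if $(\otimes_vl_v)(f)\neq0$ and $L'(\lambda\nu,1)L(\mu\nu^{-1},1)\neq0$.
\end{thm}

At each prime $v$ split in $K$, identify $B_v$ with $M_2(F_v)$ so that $K_v$ is diagonal, compatibly with a fixed maximal order for almost all $v$. Put $s_v(r)=\left(\begin{smallmatrix}\varpi_v^r&1\\0&1\end{smallmatrix}\right)$. Then
\begin{equation}\label{eq:conj}
s_v(r)^{-1}\begin{pmatrix}a&0\\0&a'\end{pmatrix}s_v(r)=\begin{pmatrix}a&\varpi_v^{-r}(a-a')\\0&a'\end{pmatrix}.
\end{equation}

\subsection{Non-vanishing}

\begin{prop}\label{prop:nonvanishing}
Let $(\lambda,\xi)$ be a pair and let $\fp\mid p$ be a prime of $F$. There is a finite order character $\nu$ of $\Gamma$, unramified outside $\fp$, such that $L'(\lambda\nu,1)L(\mu\nu^{-1},1)\neq0$.
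\end{prop}

\begin{proof}
Suppose not. Then $x_{\xi\nu}=0$ for all such $\nu$. Let $l^\fp:\pi_A\otimes\Qpb\to\pi_\fp$ be the product of the forms $l_v$ attached to $\xi$ over all $v\neq\fp$. Choose a morphism $f\in\pi_A$ with $l^\fp(f)\neq0$. After replacing $f$ by a multiple, we can find an ideal $\fc$ prime to $\fp$ with two properties: $f$ is invariant under $\widehat F^\times$ and the prime-to-$\fp$ part of $\widehat\cO_\fc^\times$, and $\xi$ factors through $G=\Gal(H/K)$, where $H=H[\fc\fp^\infty]$.

Let $\Delta$ be the torsion subgroup of $G$, and let $\Delta'\subset\Delta$ consist of the elements of the form $\rec(t)$ with $t_\fp=1$. Choosing one such $t$ for each element, put
\[
f'=\sum_{\rec(t)\in\Delta'}\xi(t)\,tf.
\]
This is an $F$-morphism from some $X_U$ to $A'=A\otimes_{\cO_A}\cO_A[\xi]$. It is non-zero in $\pi_A\otimes\Qpb$, because $l^\fp(f')=\#\Delta'\cdot l^\fp(f)$. Let $t_1,\dots,t_m\in\widehat K^\times$ represent $\Delta/\Delta'$, and define
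\[
\Xi:X_U^m\to A',\quad(x_i)_i\mapsto\sum_i\xi(t_i)f'(x_i),\qquad\qquad\mathbf x_r=\bigl([z_0,t_is_\fp(r)]\bigr)_i\in X_U^m.
\]
By \eqref{eq:shimura}, $\Xi(\mathbf x_r)=\sum_{\delta\in\Delta}\xi(\delta)\,x(s_\fp(r)f)^\delta$. Since $G/\Delta$ is a quotient of $\Gamma$, our assumption and Fourier inversion show that this is a torsion point of $A'(H)$. The torsion subgroup of $A'(H)$ is finite, as one sees from (R2) by reducing modulo two inert primes of different residue characteristics. So $\Xi$ takes finitely many values on the Zariski closure of the points $\mathbf x_r$.

The Andr\'e--Oort conjecture holds for Shimura varieties of abelian type, by Tsimerman \cite{Ts}. It says that this closure is a finite union of special subvarieties. Let $Z$ be one of them that contains $\mathbf x_r$ for infinitely many $r$. We claim that $Z$ is a geometric component of $X_U^m$.

If not, then either some coordinate is constant on $Z$, or two coordinates are related by a Hecke correspondence. This is Goursat's lemma for the $\Q$-simple group $\operatorname{Res}_{F/\Q}(B^\times/F^\times)$. Note that every automorphism of this group is inner, since it must preserve the unique split real place and so acts trivially on $F$.

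The first case is impossible, because the conductor of $[z_0,t_is_\fp(r)]$ tends to infinity with $r$. In the second case there are $i\neq j$ and $b\in\widehat B^\times$ with the following property. For infinitely many $r$, some $k_r\in K^\times$ satisfies
\[
s_\fp(r)^{-1}\,k_r^{-1}t_i^{-1}t_j\,s_\fp(r)\in UbU.
\]
By \eqref{eq:conj}, the elements $k_r^{-1}t_i^{-1}t_j$ stay in a compact subset of $\widehat K^\times$, and their $\fp$-components $(a,a')$ satisfy $a/a'\to1$. By (R1), the $k_r$ take finitely many values modulo $F^\times$, so $a=a'$ for large $r$. Then $\rec(t_i^{-1}t_j)\in\Delta'$, a contradiction. This proves the claim.

So $\Xi$ is constant on a product of geometric components, and $f'$ is constant on one geometric component of $X_U$. As $f'$ is defined over $F$ and $X_U$ is connected, $f'$ is constant on every geometric component. Since it kills the Hodge class, it is zero in $\pi_A\otimes\Qpb$. This is a contradiction.
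\end{proof}

\begin{cor}\label{cor:branches}
Every branch, of every level, contains a point $\lambda$ of type $\Sigma$ such that $L'(\lambda,1)\neq0$ if $W(\chi,\Sigma)=-1$, and $L(\lambda,1)\neq0$ if $W(\chi,\Sigma)=+1$.
\end{cor}

\begin{proof}
Take a point $\lambda_1$ of type $\Sigma$ in the branch, and $\xi_0$ as in Lemma \ref{lem:sign}(3). Apply Proposition \ref{prop:nonvanishing} to $(\lambda_1,\xi_0)$ in the first case, and to $(\lambda_1\xi_0^2,\xi_0)$ in the second.
\end{proof}

\subsection{Tame and wild norm relations}

Suppose that $W(\chi,\Sigma)=-1$. A \emph{Heegner datum} for $\chi$ is a pair $(\lambda,\xi)$ of the following shape. The character $\lambda$ is a point of level $1$ and type $\Sigma$. The character $\xi$ is the product of a finite order character of $\Gamma$ and a character $\xi_0$ as in Lemma \ref{lem:sign}(3), of conductor $\fq\notin S$. For such a datum, the residual character of $\mu$ is ramified at $\fq$.

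\begin{prop}\label{prop:heegner}
A Heegner datum gives a finite extension $\cO'$ of $\cO$ and classes $y_n\in H^1(K,T_n)\otimes_\cO\cO'$, for $n\in\cN$, with the following properties.
\begin{enumerate}
\item $\Norm(y_{n\ell})=Q_\ell\,y_n$ for an element $Q_\ell\in R_n\otimes\cO'$. If $w$ is either prime above $\ell$ and $\mu(\sigma_w)-1$ is a unit, then $Q_\ell$ is congruent modulo $N\ell-1$ to a unit multiple of $\theta(\sigma_w)-1$.
\item $y_n$ is unramified outside $S$ and $n$. It is locally trivial at every prime $w\notin\Sigma$ above $S$.
\item For every finite order character $\nu$ of $G_1$, we have $y_1(\lambda\nu)\neq0$ if and only if $L'(\lambda\nu,1)L(\mu\nu^{-1},1)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The vector.} At a split prime $v$ we use the Kirillov model for an additive character $\psi$ of level zero. In this model $l_v(f)=\int f(y)\omega(y)\,d^\times y$, where $\omega$ is the component of $\xi\nu$ at the first prime above $v$. The integral converges because $\pi_v$ is tempered. Define $f=\otimes_vf_v$ as follows.
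\begin{itemize}
\item If $v\in\cL$, then $f_v$ is spherical.
\item If $v$ is not split, then $f_v$ is an eigenvector of $K_v^\times$ with character $\xi_v^{-1}$. It is spherical for almost all such $v$.
\item If $v\in S$ is split and prime to $p$, then $f_v$ is the characteristic function of $\cO_{F_v}^\times$.
\item If $v=\fp\mid p$, let $\alpha_\fp$ be the smooth character of $F_\fp^\times$ given by $\varphi$ at the prime in $\Sigma^\cc$. Its values are $p$-adic units, and $\alpha_\fp(\varpi_\fp)$ has complex absolute value $(N\fp)^{1/2}$. The representation $\pi_\fp$ is induced from $\alpha_\fp|\cdot|^{1/2}$ and its inverse. We take $f_\fp(y)=\alpha_\fp(y)|y|\,1_{\cO_{F_\fp}}(y)$.
\end{itemize}
For $v\nmid p$ we have $l_v(f_v)\neq0$ for every $\nu$. For $\fp\mid p$, the value $l_\fp(s_\fp(r)f_\fp)$ is a non-zero multiple of
\[
\int_{\varpi_\fp^{-r}\cO_{F_\fp}}\psi(y)\,\alpha_\fp\omega(y)\,|y|\,d^\times y.
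\]
Let $r$ be large. If $\alpha_\fp\omega$ is ramified, this is a non-zero multiple of a Gauss sum. Otherwise it is a non-zero multiple of $\alpha_\fp\omega(\varpi_\fp)-1$. In both cases it is non-zero.

The vector $f_\fp$ is fixed by $\left(\begin{smallmatrix}u&b\\0&1\end{smallmatrix}\right)$ for $b$ integral and $u$ close to $1$. It is an eigenvector of $U_\fp=\sum_{b\bmod\fp}\left(\begin{smallmatrix}\varpi_\fp&b\\0&1\end{smallmatrix}\right)$ with eigenvalue $\alpha_\fp(\varpi_\fp)$. A multiple of $f$ lifts to $\Mor_F(X_U,A)\otimes_{\cO_A}\cO'$, where $U$ is maximal at all primes in $\cL$. This module is finitely generated. So a further multiple satisfies exactly all the above invariance properties, as well as the Hecke relations at all $\ell\in\cL$.

\emph{The classes.} Let $\fp_0$ be the product of the primes of $F$ above $p$, and put $H_{n,r}=H[\fq n\fp_0^r]$. For large $r$, \eqref{eq:shimura} and \eqref{eq:conj} show that
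\[
x_{n,r}=\prod_{\fp\mid p}\alpha_\fp(\varpi_\fp)^{-r}\cdot x\Bigl(\prod_{\ell\mid n}s_\ell(1)\prod_{\fp\mid p}s_\fp(r)\,f\Bigr)
\]
lies in $A(H_{n,r})\otimes\cO'$. Multiplying matrices gives
\begin{align*}
\sum_{u\in(1+\fp^r)/(1+\fp^{r+1})}\left(\begin{smallmatrix}u&0\\0&1\end{smallmatrix}\right)s_\fp(r+1)f&=s_\fp(r)U_\fp f,\\
\sum_{u\in(\cO_F/\ell)^\times}\left(\begin{smallmatrix}u&0\\0&1\end{smallmatrix}\right)s_\ell(1)f&=\bigl(\varphi(\sigma_\fl)+\varphi(\sigma_{\flb})\bigr)f-\left(\begin{smallmatrix}\varpi_\ell&0\\0&1\end{smallmatrix}\right)f-\left(\begin{smallmatrix}1&0\\0&\varpi_\ell\end{smallmatrix}\right)f.
\end{align*}
By (R1), the points $x_{n,r}$ are therefore norm compatible in $r$, and the norm of $x_{n\ell,r}$ is
\[
\bigl(\varphi(\sigma_\fl)+\varphi(\sigma_{\flb})-\sigma_\fl-\sigma_{\flb}\bigr)x_{n,r}.
\]

Fix a non-zero $G_K$-map $T_pA\otimes\cO'\to\cO'_\varphi$. Over $H_{n,r}$ we have $\cO'_\varphi=\cO'_\lambda$, so the Kummer map sends $x_{n,r}$ to $H^1(H_{n,r},\cO'_\lambda)$. Corestrict to $K[n\fp_0^r]$ and take the limit over $r$. Since $\lambda/\chi$ factors through $G_1$, the result is a class
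\[
y_n\in H^1_{\rm Iw}(K[np^\infty],\cO'_\lambda)\simeq H^1(K,T_n)\otimes\cO'.
\]

\emph{Proof of (1).} Let $w\mid\ell$, and put $a=\varphi(\sigma_w)$ and $t=\theta(\sigma_w)$. The action of $\sigma_w$ on points becomes multiplication by $a/t$, and $\sigma_{\bar w}=\sigma_w^{-1}$ on ring class fields. So the relation holds with
\[
Q_\ell=a+\frac{N\ell}{a}-\frac at-\frac ta\equiv-\frac at\,(1-t)\Bigl(1-\frac{t}{a^2}\Bigr)\pmod{N\ell-1}.
\]
Modulo the maximal ideal, $t/a^2$ is $\mu(\sigma_w)^{-1}$.

\emph{Proof of (2).} At a prime $w$ above $\Sigma^\cc$, the Kummer class of $x_{n,r}$ lies in $H^1_f$, so it is torsion. It therefore lies in the finite group $H^0(H_{n,r,w},\cO'_\varphi\otimes\Q_p/\Z_p)$. The tower is infinitely ramified at $w$, while $\varphi$ has finite order on inertia. Hence these groups have no non-zero universal norms, and $y_n$ is trivial at $\Sigma^\cc$.

Outside $S$, $n$ and $\fq$, the variety $A$ has good reduction and $y_n$ is unramified. If $w$ is not split over $F$, then $H^1(K_w,T_n)=H^1(K_w,\cO_\chi)\otimes R_n$ by (R2), and $H^1(K_w,\cO_\chi)$ is finite because $\chi$ agrees with $\lambda$ at $w$. If $w\nmid p$ is split and lies above $S$, then $\chi$ is ramified at $w$. In that case $H^1(K_w,T_n)$ embeds in $H^1(I_w,\cO_\chi)\otimes R_n$, and $H^1(I_w,\cO_\chi)$ is finite. So one power of $p$, independent of $n$, kills the localizations of $y_n$ at $\fq$ and at the primes above $S$ not dividing $p$. We multiply all the $y_n$ by this power.

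\emph{Proof of (3).} Up to a non-zero scalar, $y_1(\lambda\nu)$ is the first component in \eqref{eq:split} of the Kummer image of $x_{\xi\nu}(\prod_\fp s_\fp(r)f)$, for large $r$. By Theorem \ref{thm:YZZ}, this point is non-zero exactly when $L'(\lambda\nu,1)L(\mu\nu^{-1},1)\neq0$. In that case the second component vanishes by Proposition \ref{prop:rank0}, so the first does not.
\end{proof}

\section{Selmer groups}

\subsection{Selmer complexes and alternating matrices}\label{subsec:complex}

Let $R=R_n$, let $S_n=S\cup\{\ell\mid n\}$, and let $\bT=\Ind_K^FT_n$. The determinant is a perfect alternating pairing $\bT\times\bT\to R(1)$. For $v\in S_n$ we define a local condition $U_v\to C^\bullet(G_{F_v},\bT)$ on continuous cochains.
\begin{itemize}
\item If $v=w\bar w$ is split, we choose $w$ once and for all, with $w\in\Sigma$ if $v\mid p$ and $w=\fl$ if $v=\ell$. Locally $\bT$ is the sum of two isotropic lines $T_w$ and $T_{\bar w}$, and we put $U_v=C^\bullet(G_{F_v},T_w)$. We call $\bar w$ a \emph{strict} prime.
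\item If $v$ is not split, then locally $\bT=\bT_0\otimes_\cO R$, where $\bT_0=\Ind\cO_\chi$ has finite local cohomology. We put $U_v=\tau_{\leq1}C^\bullet(G_{F_v},\bT_0)\otimes_\cO R$. This is a complex of finite free modules in degrees $0$ and $1$.
\end{itemize}
Following Nekov\'a\v{r} \cite[Ch.~6]{N1}, put
\[
C_n=\Cone\Bigl(C^\bullet(G_{F,S_n},\bT)\oplus\bigoplus_{v\in S_n}U_v\to\bigoplus_{v\in S_n}C^\bullet(G_{F_v},\bT)\Bigr)[-1],
\]
and let $\cS_n=H^1(C_n)$ and $\cX_n=H^2(C_n)$. The complex $C_n$ is perfect, and its formation commutes with change of coefficients.

By (R2), $H^0(K_{\bar w},T_n)=0$ at the strict primes. So $\cS_n$ is the group of classes in $H^1(K,T_n)$ which are unramified outside $S_n$ and trivial at the strict primes. In particular $\cS_n\subset\Sel_\Sigma(K[np^\infty],\cO_\chi)$ and $y_1\in\cS_1\otimes\cO'$. For an algebraic point $\chi'$, \S\ref{subsec:signs} gives
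\begin{equation}\label{eq:control}
H^1(C_n\otimes_{R,\chi'}\Qpb)=\Sel_\Sigma(K,V_{\chi'}).
\end{equation}

Each $U_v$ is isotropic for the cup product with values in $\tau_{\geq2}C^\bullet(G_{F_v},R(1))$. For non-split $v$, this holds because $H^1(F_v,\bT_0)$ is finite and $H^2(F_v,\cO(1))=\cO$. We obtain a pairing $C_n\otimes^{\mathbf L}C_n\to R[-3]$ \cite[\S6.3]{N1}. On cohomology it is given as follows. Let $(x,x_v^+,a_v)$ and $(y,y_v^+,b_v)$ be cocycles of degrees $1$ and $2$, where $da_v=x_v-x_v^+$ and $db_v=y_v-y_v^+$. Choose a cochain $h$ on $G_{F,S_n}$ with $dh=x\cup y$. Then
\begin{equation}\label{eq:pairing}
\langle x,y\rangle=\sum_{v\in S_n}\inv_v(h_v-a_v\cup y_v+x_v^+\cup b_v).
\end{equation}

\begin{prop}\label{prop:alt}
There are a finite free $R$-module $M$ and an alternating map $\Phi_n:M\to M^*$, zero modulo the maximal ideal, such that
\[
C_n\simeq[M\xrightarrow{\ \Phi_n\ }M^*]
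\]
in degrees $1$ and $2$. After any change of coefficients, the pairing between $H^1$ and $H^2$ is induced by the evaluation pairing between $M$ and $M^*$.
\end{prop}

\begin{proof}
Over the residue field, each $U_v$ is its own exact orthogonal complement. This is clear for split $v$. For non-split $v$, the complex $U_v\otimes\FF$ has the same $H^0$ as the full local complex and has no $H^2$. Its $H^1$ embeds in the local $H^1$ as an isotropic subspace of dimension $\dim H^0=\frac12\dim H^1$. By Poitou--Tate duality for Selmer complexes \cite[Thm.~6.3.4]{N1}, the pairing on $C_n\otimes\FF$ is perfect.

Since there are strict primes, $H^0(C_n\otimes\FF)=0$, and so $H^3(C_n\otimes\FF)=0$. Hence $C_n$ has a minimal model $[M\xrightarrow{\partial}M']$ in degrees $1$ and $2$. The pairing is given by bilinear forms $\beta$ on $M\times M'$ and $\beta'$ on $M'\times M$, which satisfy $\beta(x,\partial x')=\beta'(\partial x,x')$.

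The cup product of cochains is commutative up to the natural homotopy $\cup_1$, and $\cup_1$ vanishes on $U_v^1\times U_v^2$. As the pairing on $\bT$ is alternating, $\beta'(y,x)=-\beta(x,y)$ on cohomology, with any coefficients (compare \cite[\S6.6]{N1}). Thus
\[
\beta''(x,y)=\tfrac12\bigl(\beta(x,y)-\beta'(y,x)\bigr)
\]
induces the same pairings on cohomology as $\beta$. In particular it is perfect. It also satisfies $\beta''(x,\partial x)=0$. We use it to identify $M'$ with $M^*$.
\end{proof}

The definition and the proposition apply without change to a single point $\chi'$ of level $1$, with coefficients in the ring of integers of $\Q_p(\chi')$.

\subsection{Kolyvagin's argument at split primes}

A point $\chi'$ of level $1$ is \emph{good} if
\begin{enumerate}
\item[(G1)] $\chi'$ is non-trivial on $G_{K_w}$ for every $w\in\Sigma^\cc$, and
\item[(G2)] $\chi'^{\,\cc}$ is not a conjugate of $\chi'$ under $\Gal(\Qpb/\Q_p)$.
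\end{enumerate}
Points of type $\Sigma$ are good. For (G2), note that on an inertia group at $\Sigma^\cc$ such a character has finite order, while its $\cc$-conjugate does not.

\begin{prop}\label{prop:koly}
Let $(y_n)$ be the classes attached to a Heegner datum, and let $\chi'$ be a good point. Let $\cO_1$ be the ring of integers of $\Q_p(\chi')$, and let $C$ be the Selmer complex of $\chi'$ over $\cO_1$. There is an integer $N$ such that, if $y_1(\chi')\neq0$, then
\[
H^2(C)\simeq\cO_1\oplus\bigoplus_{j=1}^s(\cO_1/a_j)^2\qquad\text{with all }a_j\neq0,
\]
and $p^Ny_1(\chi')$ is divisible by $a_1\cdots a_s$ in $H^1(C)\otimes\overline\Z_p$. Moreover, the points $\chi'\rho$ with $\rho:\Gamma\to\Z_p^\times$ close enough to $1$ are good, and one $N$ works for all of them.
\end{prop}

\begin{proof}
Write $\chi'=\chi\nu^{-1}$, and enlarge $\cO'$ to contain the values of $\nu$. Write $C=[M\xrightarrow{\Phi}M^*]$. Choose a basis of $M$ consisting of a basis of $\ker\Phi$ and of pairs $u_j,u_j'$, for $1\leq j\leq s$, which span mutually orthogonal planes and satisfy $\Phi(u_j)(u'_j)=a_j\neq0$. Stars denote the dual basis. Since $y_1(\chi')\neq0$, some basis vector $u_0$ of $\ker\Phi$ satisfies $t_0:=u_0^*(y_1(\chi'))\neq0$.

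Fix a large integer $k$ and put $\Omega=\cO_1/p^k$. In this proof $\fl$ may be either prime above $\ell\in\cL$. Call $\fl$ \emph{admissible} if $N\ell\equiv\chi'(\sigma_\fl)\equiv1\pmod{p^k}$ and $\mu(\sigma_\fl)-1$ is a unit. Below, $n$ is a product of primes $\ell$, each with a chosen admissible $\fl$. We write $b$ for a large enough power of $p$, independent of $k$ and $n$.

\emph{Step 1: derivative classes.} Let $h=\#\Delta_1$. For $w\mid n$, let $\tau_w$ generate the maximal pro-$p$ quotient of the inertia group at $w$. Since $h$ kills $\operatorname{Ext}(G_1,\Z/p^k)$, (R1) gives a homomorphism $\psi_\ell:G_\ell\to\Z/p^k$ with $\psi_\ell(\tau_\fl)=h$. Consider the map
\[
R_n\otimes\cO'\to\cA_n:=(\cO'/p^k)\dBr{\Gamma}[X_\ell:\ell\mid n]/(X_\ell^2),\qquad g\mapsto\nu(g)[g]\prod_{\ell\mid n}(1+\psi_\ell(g)X_\ell).
\]
Let $\gamma_n:G_K\to\cA_n$ be the image of the cocycle $y_n^\natural$ of \eqref{eq:canonical}. By Proposition \ref{prop:heegner}(1), there is an identity of cocycles
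\begin{equation}\label{eq:modX}
\gamma_n\equiv(\text{unit})\cdot(\theta(\sigma_\fl)-1)\,\gamma_{n/\ell}\pmod{X_\ell}.
\end{equation}
After setting $\Gamma=1$, the element $\theta(\sigma_\fl)-1$ lies in the ideal generated by the variables. By induction on $n$, the cocycle $\gamma_n$ then becomes divisible by every $X_\ell$. So it becomes $\prod_{\ell\mid n}X_\ell\cdot\kappa_n$, where $\kappa_n$ is a cocycle with values in $(\cO'/p^k)(\chi')$. The class of $\kappa_1$ is $e\,y_1(\chi')$.

Apply $\gamma_n$ to the relation $\sigma_\fl\tau_\fl\sigma_\fl^{-1}=\tau_\fl^{N\ell}$. As $N\ell\equiv1\pmod{p^k}$ and $\theta(\tau_\fl)=1-hX_\ell$, we obtain
\[
(\theta(\sigma_\fl)-1)\gamma_n(\tau_\fl)=-hX_\ell\,\gamma_n(\sigma_\fl).
\]
By (R2), $\theta(\sigma_\fl)-1$ is not a zero divisor in $\cA_n$. So we may substitute \eqref{eq:modX} and cancel it. This gives
\begin{equation}\label{eq:fs}
\kappa_n(\tau_\fl)=(\text{unit})\cdot h\,\kappa_{n/\ell}(\sigma_\fl).
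\end{equation}

Let $w\notin\Sigma$ lie above $S$. There is $g_w\in G_{K_w}$ with $\chi'(g_w)\neq1$. This is (G1) if $w\mid p$, and otherwise $\chi'$ is ramified at $w$ or agrees there with $\lambda$. Since $\gamma_n$ is a coboundary on $G_{K_w}$, we have
\[
(\theta(g_w)-1)\gamma_n(g)=(\theta(g)-1)\gamma_n(g_w)\qquad(g\in G_{K_w}).
\]
Hence $(\chi'(g_w)-1)\kappa_n$ is a coboundary on $G_{K_w}$.

Let $C^n$ be the Selmer complex of $\Omega(\chi')$ with the conditions $U_v$ at $S$ and no condition at the primes above $n$. We have shown that $b\kappa_n$ lifts to a class $\tilde\kappa_n\in H^1(C^n)\otimes_{\cO_1}\cO'$. We take $\tilde\kappa_1=be\,y_1(\chi')$. The kernel of $H^1(C^n)\to H^1(K,\Omega(\chi'))$ comes from the groups $H^0$ at the strict primes, so it is killed by $\prod_w(\chi'(g_w)-1)$.

\emph{Step 2: choice of primes.} We claim that for any two linear forms $\beta,\beta':H^1(C^n)\to\Omega$ there is an admissible $\fl\nmid n$ such that
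\begin{equation}\label{eq:cheb}
x(\sigma_\fl)=b\beta(x),\qquad x(\sigma_{\flb})=b\beta'(x)\qquad\text{for all }x\in H^1(C^n).
\end{equation}
Let $Y$ be the image of $H^1(C^n)$ in $H^1(K,\Omega(\chi'))$, and put $Y^*=\Hom(Y,\Omega)$. Let $L/K$ be the abelian extension cut out by $\chi'$ and $\chi'^{\,\cc}$ modulo $p^k$ and by the residual character of $\mu$. It contains $\mu_{p^k}$ and is Galois over $F$. Consider the homomorphism
\[
G_L\to Y^*\oplus Y^*,\qquad\sigma\mapsto\bigl(x\mapsto x(\sigma),\ x\mapsto x(\cc\sigma\cc^{-1})\bigr).
\]
Its image is stable under the $\Z_p$-algebra generated by the elements $(\chi'(g),\chi'^{\,\cc}(g))$ with $g\in G_K$. By (G2), this algebra has finite index in $\cO_1\times\cO_1$. The kernel of restriction from $K$ to $L$ is killed by $e$, because $g_0$ is central in $\Gal(L/K)$. So the $\cO_1$-span of each projection of the image contains $eY^*$. Hence the image contains $p^j(Y^*\oplus Y^*)$ for some $j$ independent of $k$ and $n$. In particular some $\sigma\in G_L$ maps to $(b\beta,b\beta')$.

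Multiply $\sigma$ by an inertia element at $\fq$ on which the residual character of $\mu$ is non-trivial. This does not change the values of $\chi'$, of $\varepsilon$, or of the classes in $Y$, which are all unramified at $\fq$. The claim now follows from the Chebotarev density theorem.

\emph{Step 3: the induction.} The cone of $C\otimes\Omega\to C^n$ is the sum of the singular local complexes at the primes $w\mid n$. Each has $H^0=0$ and $H^1\simeq\Omega$, by evaluation at $\tau_w$. Let
\[
\delta_w\in H^2(C\otimes\Omega)=\Hom(H^1(C\otimes\Omega),\Omega)
\]
be the image of the generator. By Poitou--Tate duality, $\delta_w$ is a unit multiple of $x\mapsto x(\sigma_{\bar w})$. For any choice of lifts of the $\delta_w$ to $M^*/p^k$, we get an isomorphism
\begin{equation}\label{eq:model}
H^1(C^n)\simeq\Bigl\{(v,(t_w))\in M/p^k\oplus\bigoplus_{w\mid n}\Omega\ :\ \Phi v+\sum_wt_w\delta_w=0\Bigr\}.
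\end{equation}
Here $t_w$ is the value of the class at $\tau_w$, and $H^1(C\otimes\Omega)$ consists of the pairs $(v,0)$.

Put $d_j=(p^k/a_j)u_j\in H^1(C\otimes\Omega)$. We construct $n_i=\ell_1\cdots\ell_i$ and linear forms $\beta_i$ on $H^1(C^{n_i})$ such that:
\begin{enumerate}
\item[(i)] $d_j(\sigma_w)=0$ for all $w\mid n_i$ and $j>i$;
\item[(ii)] $\beta_i(d_j)=0$ for all $j$;
\item[(iii)] $a_1\cdots a_i\,\beta_i(\tilde\kappa_{n_i})=(\text{unit})\cdot(hb^2)^i\,be\,t_0$ in $\cO'/p^k$.
\end{enumerate}
For $i=0$ take $\beta_0=u_0^*$. Given $n_i$ and $\beta_i$, choose $\fl=\fl_{i+1}$ as in \eqref{eq:cheb}, with $\beta=\beta_i$ and $\beta'(v,t)=u_{i+1}^*(v)$. Then (i) holds for $i+1$.

We now choose the lifts in \eqref{eq:model} for $n_{i+1}$. We lift $\delta_\fl$ to a unit multiple of $bu_{i+1}^*$. By (i) and (ii), every other $\delta_w$ kills $d_{i+1}$. Since $\Omega$ is self-injective, we can lift it to a form that kills $u_{i+1}$. Put $\beta_{i+1}(v,t)=u_{i+1}'^{\,*}(v)$, which satisfies (ii). Evaluating the equation in \eqref{eq:model} at $u_{i+1}$ gives
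\[
a_{i+1}\beta_{i+1}(x)=(\text{unit})\cdot b\,x(\tau_\fl)\qquad\text{for all }x\in H^1(C^{n_{i+1}}).
\]
By \eqref{eq:fs} and \eqref{eq:cheb}, $\tilde\kappa_{n_{i+1}}(\tau_\fl)$ is a unit multiple of $hb\,\beta_i(\tilde\kappa_{n_i})$. This proves (iii) for $i+1$.

Suppose that $\ker\Phi$ had a second basis vector. We could then run the first step of the induction with this vector as $u_1=d_1$, and with $a_1=0$. This would give $hb^3e\,t_0\equiv0\pmod{p^k}$, which is false for large $k$. So $\ker\Phi=\cO_1u_0$ and $y_1(\chi')=t_0u_0$. By (iii) with $i=s$ and $k$ large, $a_1\cdots a_s$ divides $(hb^2)^sbe\,t_0$.

Finally, $b$ depends only on $e$, on the valuations of the $\chi'(g_w)-1$, and on the index that appeared in Step 2. These quantities stay finite and bounded when $\chi'$ is replaced by $\chi'\rho$ with $\rho$ close to $1$. Also $2s$ is at most the rank of $M$, which depends only on the residual character. This gives the last assertion.
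\end{proof}

\begin{cor}\label{cor:rank1}
Suppose that $W(\chi,\Sigma)=-1$.
\begin{enumerate}
\item If $\lambda$ is a point of level $1$ and type $\Sigma$ with $L'(\lambda,1)\neq0$, then $y_1(\lambda)\neq0$ for some Heegner datum.
\item If $\lambda$ is a point of any level and of type $\Sigma$ with $L'(\lambda,1)\neq0$, then $\dim\Sel_\Sigma(K,V_\lambda)=1$.
\item For every $n\in\cN$, the matrix $\Phi_n$ has odd size, and it has corank one at each minimal prime of $R_n$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Proposition \ref{prop:nonvanishing}, applied to $(\lambda,\xi_0)$, gives $\nu$ with $L(\lambda\xi_0^{-2}\nu^{-1},1)\neq0$. As $\nu$ has odd order, we may take the datum $(\lambda,\xi_0\nu^{1/2})$. Now apply Proposition \ref{prop:heegner}(3).

(2) Apply (1) and Proposition \ref{prop:koly} with $\lambda$ in place of $\chi$.

(3) By Corollary \ref{cor:branches}, part (2) and \eqref{eq:control}, the matrix $\Phi_n$ has corank one at some point of each branch. An alternating matrix has even rank, so the claim follows.
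\end{proof}

\section{Norm relations at all split primes}

In this section we suppose that $W(\chi,\Sigma)=-1$.

\subsection{Pfaffians and Euler factors}

Let $\Phi$ be an alternating matrix of odd size. Let $\pf(\Phi)$ be the column vector whose $i$-th entry is $(-1)^{i+1}$ times the Pfaffian of $\Phi$ with its $i$-th row and column removed. It is classical that
\begin{equation}\label{eq:adj}
\Phi\cdot\pf(\Phi)=0,\qquad\adj(\Phi)=\pf(\Phi)\pf(\Phi)^t.
\end{equation}
As an element of $\ker\Phi$, the vector $\pf(\Phi)$ changes only by a unit if we change the basis or add a unimodular alternating summand. By Corollary \ref{cor:rank1}(3), we obtain classes $\pf(\Phi_n)\in\cS_n$ with trivial annihilator.

\begin{prop}\label{prop:pf}
If $n\ell\in\cN$, then $\Norm(\pf(\Phi_{n\ell}))\in R_n^\times\cdot P_\ell\cdot\pf(\Phi_n)$.
\end{prop}

\begin{proof}
Write $R=R_n$, $P=P_\ell$, $C=C_n$ and $C'=C_{n\ell}\otimes R$. Let $\Phi$ and $\Phi'$ be the corresponding matrices, and put $z=\pf(\Phi)$ and $z'=\pf(\Phi')$. The image of $z'$ in $H^1(K,T_n)$ is the norm in question. Let $\cQ$ be the total ring of fractions of $R$.

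Define a complex $D$ in the same way as $C'$, but with $G_{F,S_n}$ in place of $G_{F,S_{n\ell}}$, and with the unramified quotient of $G_{F_\ell}$ in place of $G_{F_\ell}$. Forgetting the terms at $\ell$ gives a map $D\to C$, whose cone is the unramified local complex at $\flb$. Inflation gives a map $D\to C'$, whose cone is the singular local complex at $\fl$. The two expressions for $P$ in \eqref{eq:P} therefore give exact triangles
\begin{equation}\label{eq:triangles}
D\to C\to(R/P)[-1],\qquad D\to C'\to(R/P)[-2].
\end{equation}
The pairings of $C$ and $C'$ agree on $H^1(D)\times H^2(D)$. Indeed, the extra term at $\ell$ in \eqref{eq:pairing} is the invariant of an unramified $2$-cocycle, so it is zero.

As $P\notin\fn$, the complexes $C$ and $C'$ become isomorphic over $R_\fn\subset\cQ$. This isomorphism respects the pairings between $H^1$ and $H^2$, and the maps to $H^1(K,T_n)$. In particular $z'=uz$ for some $u\in\cQ^\times$. We must show that $u\in PR^\times$.

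\emph{First, $u^2\in P^2R^\times$.} The inverse determinants \cite{KM} of $C$, $C'$ and $D$ are free $R$-modules of rank one inside $\Hom(H^2(D)\otimes\cQ,H^1(D)\otimes\cQ)$. For a two-term complex of generic corank one, this module is generated by the adjugate of the differential. By \eqref{eq:adj}, the generator is $y\mapsto\langle z,y\rangle z$ for $C$, and $y\mapsto\langle z',y\rangle z'$ for $C'$. By \eqref{eq:triangles}, the module of $C'$ is $P$ times that of $D$, which is $P$ times that of $C$. This proves the claim.

\emph{Second, $u\in R_\fn$.} Over the local ring $R_\fn$, each of $\Phi$ and $\Phi'$ is the orthogonal sum of a unimodular form and a form that vanishes modulo the maximal ideal. We discard the unimodular parts, which changes $z$ and $z'$ by units of $R_\fn$. The remaining complexes are minimal, so our isomorphism is given by an isomorphism of complexes. Use it to identify the terms of degree one. Then $\Phi'=J\Phi$ for an invertible matrix $J$ over $R_\fn$, and the compatibility of the pairings says that $z^tJ=z^t$.

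For a variable $X$, the matrix $(X-J)\Phi=X\Phi-\Phi'$ is alternating and kills $z$. Hence
\[
\pf(X\Phi-\Phi')=q(X)z
\]
for a monic polynomial $q\in\cQ[X]$ with $q(0)=\pm u$. By \eqref{eq:adj},
\[
q(X)^2zz^t=\adj(\Phi)\adj(X-J)=zz^t\adj(X-J)=\frac{\det(X-J)}{X-1}\,zz^t.
\]
So $q^2\in R_\fn[X]$. Since $q$ is monic and $2$ is invertible, we can solve for the coefficients of $q$ from the top down. Hence $q\in R_\fn[X]$, and $u\in R_\fn$.

\emph{Conclusion.} The element $v=u/P$ lies in $R_\fn$, and $v^2\in R^\times$. Its image in the fraction field of $R/\fn=\FF\dBr{\Gamma}$ lies in $\FF\dBr{\Gamma}^\times$, because this ring is normal. Thus $v^2$ is a square modulo the maximal ideal of $R$. By Hensel's lemma, $v^2=v_0^2$ for some $v_0\in R^\times$. As $R_\fn$ is local and $2$ is invertible, $v=\pm v_0$.
\end{proof}

\subsection{The optimal Euler system}

Enumerate $\cL=\{\ell_1,\ell_2,\dots\}$ and put $N_i=\ell_1\cdots\ell_i$. For $m\in\cN$ write $P_m=\prod_{\ell\mid m}P_\ell$.

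\begin{thm}\label{thm:optimal}
There are classes $\bz_n^0\in R_n^\times\pf(\Phi_n)$, for $n\in\cN$, which satisfy properties {\rm(a)} and {\rm(b)} of Theorem \ref{thmA}. We have $\Fitt^1_{R_n}(\cX_n)=I(\bz_n^0)^2$. For an algebraic point $\chi'$ of level $n$, we have $\bz_n^0(\chi')\neq0$ if and only if $\dim\Sel_\Sigma(K,V_{\chi'})=1$.
\end{thm}

\begin{proof}
The maps $R_{n\ell}^\times\to R_n^\times$ are surjective. By Proposition \ref{prop:pf}, we can choose the classes $\bz^0_{N_i}$ one after another so that $\Norm(\bz^0_{N_{i+1}})=P_{\ell_{i+1}}\bz^0_{N_i}$.

Now let $n\mid N_i$. By Proposition \ref{prop:pf} again, there is $\bz_n^0\in R_n^\times\pf(\Phi_n)$ with $\Norm(\bz^0_{N_i})=P_{N_i/n}\bz^0_n$. The module $R_n\pf(\Phi_n)$ is free and the $P_\ell$ are not zero divisors, so we may cancel Euler factors in it. It follows that $\bz_n^0$ is unique, that it is independent of $i$, and that (a) holds. Property (b) holds because $\pf(\Phi_n)$ has trivial annihilator.

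The ideal $\Fitt^1(\cX_n)$ is generated by the entries of $\adj(\Phi_n)$, so it equals $I(\bz_n^0)^2$ by \eqref{eq:adj}. The same identity shows that $\pf(\Phi_n)$ is non-zero at $\chi'$ exactly when $\Phi_n$ has corank one there. We conclude by \eqref{eq:control}.
\end{proof}

\section{Arithmetic applications}

\subsection{On the Heegner point main conjecture}\label{subsec:IMC}

Suppose that $W(\chi,\Sigma)=-1$. Let $\cH\subset\cS_1$ be the $R_1$-submodule generated by the images of the classes $y_1\in\cS_1\otimes\cO'$, for all Heegner data, under all $\cO$-linear maps $\cO'\to\cO$.

\begin{thm}\label{thm:IMC}
The modules $\cS_1$ and $\cX_1$ have rank one on every branch. If $d\geq2$, then $\cH\subset R_1[1/p]\,\bz_1^0$. In that case, after multiplication by a power of $p$, every $y\in\cH$ is the base class of a system satisfying {\rm(a)}. If moreover $y$ has trivial annihilator, then in $R_1[1/p]$ we have
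\[
\chr(\cX_{1,\rm tors})=\chr(\cS_1/R_1\bz_1^0)^2\supset\chr(\cS_1/R_1y)^2.
\]
\end{thm}

\begin{proof}
The first assertion is Corollary \ref{cor:rank1}(3). Fix a Heegner datum. Then $y_1=a\bz_1^0$ for some $a$ in the total ring of fractions of $R_1\otimes\cO'$. After enlarging $\cO'$, the ring $R_1\otimes\cO'[1/p]$ is a product of copies of the factorial ring $\cO'\dBr{\Gamma}[1/p]$, one for each branch. Suppose that on some branch $a=f/g$, with $f$ and $g$ coprime and $g$ not a unit. Let $Z$ be an irreducible component of the zero locus of $g$ in the rigid analytic space of points of this branch. It has dimension $d-1\geq1$.

We first show that (G1) holds on a dense Zariski open subset of $Z$. Let $w\in\Sigma^\cc$, with decomposition group $\Gamma_w\subset\Gamma$. The locus of points which are trivial on $G_{K_w}$ is empty or has codimension equal to the rank of $\Gamma_w$. If it contained $Z$, then $\Gamma_w$ would have rank one, so the inertia group would have finite index in $\Gamma_w$. Write a point of $Z$ as $\lambda\rho$, with $\lambda$ of type $\Sigma$ and $\rho$ a character of $\Gamma$. On $G_{K_w}$ we would have $\rho=\lambda^{-1}$. This character would have finite order on inertia, hence finite order, contradicting the purity of $\lambda$.

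Let $Z'\subset Z$ be the dense open subset where (G1) holds and $f\neq0$. At a point $\chi'$ where (G2) fails, the trace to $\Q_p$ of $\log(\chi'/\chi'^{\,\cc})(\sigma)$ vanishes for every $\sigma\in G_K$. As $Z'$ has positive dimension, one of these logarithms is a non-constant analytic function on $Z'$. Its image contains a disc, and hence an element of non-zero trace. So $Z'$ contains a good point $\chi'$.

Choose characters $\rho:\Gamma\to\Z_p^\times$ tending to $1$ such that $f$, $g$ and $\bz_1^0$ are non-zero at $\chi'\rho$. In the notation of Proposition \ref{prop:koly}, the coordinates of $\bz^0_1$ at $\chi'\rho$ generate the ideal $(a_1\cdots a_s)$, by the formula for the Fitting ideal. That proposition then shows that $p^Na(\chi'\rho)$ is integral, with $N$ independent of $\rho$. But $a(\chi'\rho)$ is unbounded, since $f(\chi')\neq0$ and $g(\chi')=0$. This contradiction proves that $a\in R_1\otimes\cO'[1/p]$. Hence $\cH\subset R_1[1/p]\bz_1^0$.

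If $p^jy=a_1\bz_1^0$ with $a_1\in R_1$, lift $a_1$ to an element $(a_n)$ of $\varprojlim_nR_n$. Then the classes $a_n\bz_n^0$ satisfy (a). Finally, at a height one prime of $R_1[1/p]$, we can put $\Phi_1$ in the normal form used in Proposition \ref{prop:koly}. This shows that $\cX_{1,\rm tors}$ has twice the length of $\cS_1/R_1\bz^0_1$ there.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
If $W(\chi,\Sigma)=-1$, there are classes $\bz_n\in R_n\bz_n^0$, with $\bz_1\in\cH$, which satisfy properties {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem \ref{thmA}. If $W(\chi,\Sigma)=+1$, then $\Sel_\Sigma(K[np^\infty],\cO_\chi)=0$ for every $n\in\cN$.
\end{thm}

\begin{proof}
Suppose that $W(\chi,\Sigma)=-1$. Let $\mathcal Y_n$ be the countable set of points $\lambda$ of level $n$ and type $\Sigma$ with $L'(\lambda,1)\neq0$. By Corollary \ref{cor:rank1}(2) and Theorem \ref{thm:optimal}, $\bz_n^0$ is non-zero at every point of $\mathcal Y_n$.

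Every element of $\cH$ vanishes at the points of level $1$ and type $\Sigma$ outside $\mathcal Y_1$. Indeed, each generator of $\cH$ is a linear combination of the conjugates of some $y_1$ under $\Gal(\Qpb/E)$. These conjugates are classes attached to the conjugate Heegner data, so Proposition \ref{prop:heegner}(3) applies to them.

On the other hand, at each point of $\mathcal Y_1$ some element of $\cH$ is non-zero, by Corollary \ref{cor:rank1}(1). Let $y^{(0)},\dots,y^{(m)}$ generate $\cH$. For all but countably many $t\in\Z_p$, the class $y=\sum_it^iy^{(i)}$ is non-zero at every point of $\mathcal Y_1$. Fix such a $y$.

We claim that some $a_1\in R_1$ is non-zero at every point of $\mathcal Y_1$ and satisfies $a_1\bz_1^0\in\cH$. If $d\geq2$, Theorem \ref{thm:IMC} lets us take $a_1\bz_1^0=p^jy$. If $d=1$, the same countability argument gives a linear form $\beta:M\to R_1$ such that $a_1=\beta(y)$ is non-zero at every point of $\mathcal Y_1$. As $\cS_1$ is torsion-free of rank one, $a_1\bz_1^0=\beta(\bz_1^0)y\in\cH$.

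Next we lift $a_1$ to an element $(a_n)$ of $\varprojlim_nR_n$ such that $a_n$ is non-zero at every point of $\mathcal Y_n$. Suppose that $a_{N_i}$ has been chosen. Let $a'$ be a lift to $R_{N_{i+1}}$, and let $\tau$ generate the kernel of $G_{N_{i+1}}\to G_{N_i}$. The element $\tau-1$ is non-zero at every point which is not of level $N_i$. So we may take $a_{N_{i+1}}=a'+t(\tau-1)$, for any $t\in\Z_p$ outside a countable set.

The classes $\bz_n=a_n\bz_n^0$ satisfy (a) and (c). They satisfy (b) because $\mathcal Y_n$ meets every branch, by Corollary \ref{cor:branches}.

Now suppose that $W(\chi,\Sigma)=+1$. By Corollary \ref{cor:branches}, Proposition \ref{prop:rank0} and \eqref{eq:control}, $\det\Phi_n$ is non-zero on every branch. So $\Sel_\Sigma(K,V_\lambda)=0$ for a Zariski dense set of points $\lambda$ of type $\Sigma$. Let $x\in\Sel_\Sigma(K[np^\infty],\cO_\chi)$. The $R_n$-valued cocycle $x^\natural$ vanishes at all these points, so it is zero, and $ex=0$. The group $H^1(K,T_n)$ has no $p$-torsion, since $H^0(K,T_n\otimes_\cO\FF)=0$. Hence $x=0$.
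\end{proof}

\subsection{On generic ranks}

For $\fp\mid p$, let $\Gamma_\fp$ be the largest torsion-free quotient of $\Gamma$ which is unramified outside $\fp$. The following result gives, for odd $p$, the generic rank predicted by Burungale--Disegni \cite[\S1.2]{BD}.

\begin{cor}
Let $\lambda$ be self-dual of type $\Sigma$ with $W(\lambda)=-1$, and let $\Gamma'$ be $\Gamma$ or $\Gamma_\fp$. For all finite order characters $\nu$ of $\Gamma'$ outside a proper Zariski closed subset,
\[
\operatorname{ord}_{s=1}L(\lambda\nu,s)=\dim H^1_f(K,V_{\lambda\nu})=1.
\]
These Selmer groups are spanned by the specializations of one norm compatible family of Heegner points.
\end{cor}

\begin{proof}
Take $\chi=\lambda$ and a Heegner datum $(\lambda,\xi)$. By Propositions \ref{prop:nonvanishing} and \ref{prop:heegner}(3), $y_1(\lambda\nu)\neq0$ for some finite order character $\nu$ of $\Gamma'$. So the coordinates of $y_1$ cut out a proper closed subset of the characters of $\Gamma'$. Outside it, apply Proposition \ref{prop:heegner}(3) and Corollary \ref{cor:rank1}(2).
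\end{proof}

\end{document}
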